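# The iterated bootstrap is accurate to every order in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study simultaneous confidence intervals for a mean in $\mathbb R^d$, where $d$ may be much larger than the sample size $n$. We prove that $k$ levels of bootstrap calibration give coverage error $n^{-k/2}$ for one-sided intervals and $n^{-k}$ for symmetric intervals, up to a power of $\log(dn)$. For data satisfying a Cramér-type condition, this holds for Efron's ordinary resampling. After slightly smoothing the data, it holds for all sub-exponential laws with variances bounded below, including discrete laws and singular covariances. We also prove Edgeworth expansions of every order over rectangles, assuming Cramér's condition only for low-dimensional marginals.

## 1. Introduction

### Previous results

In fixed dimension, each bootstrap calibration gains a factor $n^{-1/2}$ in one-sided coverage and $n^{-1}$ in two-sided coverage (Beran [2], Hall and Martin [9]). Does this remain true for maximum statistics when $d\gg n$?

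Chernozhukov, Chetverikov and Kato [5] proved first-order validity of the bootstrap in this regime. Gaussian approximation at rate $n^{-1/2}$, up to logarithms, is now known for unrestricted covariance [6, 13], and [13] also treats the Gaussian multiplier bootstrap.

The best higher-order result I know is due to Koike [11]. He assumes that the covariance has smallest eigenvalue bounded below and that the data have a Stein kernel. He proves a one-term Edgeworth expansion, and coverage error $n^{-1}\operatorname{polylog}(dn)$ for a double *wild* bootstrap. Song and Feng [15] extend this to other order statistics. These results do not cover discrete data or Efron's resampling, and they do not go beyond order $n^{-1}$. Koike points out two obstacles. It is unclear how to use Cramér's condition in this setting, and the condition fails for the bootstrap distribution when $d\ge n$.

We answer the question affirmatively, for every number of iterations. The starting point is the idea of Ho and Lee [10], developed for a univariate quantile: when discreteness defeats bootstrap iteration, smooth first and then iterate the calibration. We use smoothing in the procedure, to handle discrete data. We also use it in the proof, where we show that every coverage probability in the iteration equals a smoothed one up to an arbitrarily high power of $1/n$.

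### The procedure

Let $X_1,\dots,X_n$ be i.i.d. copies of $X\in\mathbb R^d$, with mean $\mu$ and $n\ge3$. Put $\ell=\log(dn)$. For a sample $y=(y_1,\dots,y_n)$ with mean $\bar y$, define the root
$$R(y,m)=\max_j\frac{\sqrt n(\bar y_j-m_j)}{\hat\sigma_j}\quad(\nu=1),\qquad R(y,m)=\max_j\frac{\sqrt n\,|\bar y_j-m_j|}{\hat\sigma_j}\quad(\nu=2).$$
Either $\hat\sigma_j\equiv1$, or $\hat\sigma_j^2$ is the empirical variance of coordinate $j$ (replaced by 1 if it vanishes).

Choose bandwidths $h_0,\dots,h_k\ge0$. Let $Q_r(y)$ be the empirical law of $y$ convolved with $N(0,h_r^2I)$. Write $\mathbb P_Q$ for probability when $Y^*$ is an i.i.d. $n$-sample from $Q$. For $\beta\in[0,1]$ define
$$c_1(\beta;y)=\inf\{t:\mathbb P_{Q_1(y)}(R(Y^*,\bar y)\le t)\ge\beta\},$$
$$c_{r+1}(\beta;y)=c_r(\hat\beta;y),\qquad \hat\beta=\inf\{\beta'\in[0,1]:\mathbb P_{Q_{r+1}(y)}(R(Y^*,\bar y)\le c_r(\beta';Y^*))\ge\beta\},$$
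with $\hat\beta=1$ if the set is empty. Each $c_r$ is nondecreasing in $\beta$.

We apply this to $Y_i=X_i+h_0N_i$, where the $N_i$ are independent standard Gaussian vectors. The set $\{m:R(Y,m)\le c_k(\alpha;Y)\}$ is a product of intervals with nominal coverage $\alpha$. When all bandwidths vanish, $k=1$ is Efron's bootstrap and $k=2$ is the usual double bootstrap.

### Results

Write $[f]_r=\sup_x\|\nabla^rf(x)\|_1$, where $\|\cdot\|_1$ sums the absolute values of all entries. For vector-valued $f$, take the maximum over components. A vector is *$s$-sparse* if it has at most $s$ nonzero entries. For $B\ge2$, consider the following conditions.

* **(T)** $\mathbb E e^{|X_j-\mu_j|/B}\le2$ and $\operatorname{Var}X_j\ge1/B$ for every coordinate $j$.
* **(E)** $\operatorname{Var}(t\cdot X)\ge|t|^2/B$ for all $s$-sparse $t$.
* **(S)** For all $s$-sparse $t$ with $|t|\ge B$ and all complex $f\in C_b^2(\mathbb R^d)$,
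$$|\mathbb Ee^{it\cdot X}f(X)|\le(1-1/B)[f]_0+B\ell^B\big([f]_1/|t|+[f]_2/|t|^2\big).$$

**Theorem 1.** For every $k\ge1$ there is $s=s(k)$ with the following property. Let $\alpha\in[1/B,1-1/B]$, $h_0\in[0,1]$ and $h_1,\dots,h_k\in[0,\ell^B/\sqrt n]$. Assume (T) and one of:

* (a) condition (S);
* (b) condition (E) and $h_0\ge\ell/\sqrt n$;
* (c) $h_0\ge\ell^{-B}$.

Then, with $C=C(k,B)$,
$$\big|\mathbb P\big(R(Y,\mu)\le c_k(\alpha;Y)\big)-\alpha\big|\le C\ell^C\,n^{-\nu k/2}.$$

The proof also shows that $c_k(\alpha;Y)$ is, with high probability, within $C\ell^Cn^{-1/2}$ of the Gaussian critical value for the true covariance of $Y_1$. So the intervals have the usual first-order length.

With $f=1$, (S) is Cramér's condition for the $s$-dimensional marginals. It holds under Koike's assumptions, and also for many laws without a Stein kernel.

**Proposition 2.** Assume (T). Each of the following implies (S), with a larger $B$ that does not depend on $n$ or $d$.

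1. (E) holds, and $X$ has a Stein kernel $\mathsf K$ whose entries have bounded $\psi_{1/2}$-norms. Here a Stein kernel satisfies $\mathbb E(X-\mu)\cdot\nabla h(X)=\mathbb E\,\mathsf K(X)\cdot\nabla^2h(X)$ for $h\in C_b^2$.
2. For a fixed $p>0$ and every $j$, the law of $X$ dominates $p$ times the law of $V+Ue_j$. Here $U$ is uniform on $[-p,p]$, and $V$ is independent of $U$ and may depend on $j$.

For the sum itself, the ordinary Cramér condition suffices. Let $Z\sim N(0,\operatorname{Cov}X)$ and $\Phi_A(x)=\mathbb P(Z+x\in A)$. Define the Edgeworth operators by the formal identity
$$\sum_{r\ge0}\varepsilon^r\mathcal P_r=\exp\Big(\sum_{r\ge3}\varepsilon^{r-2}\operatorname{cum}_r(X)\cdot\nabla^r/r!\Big).$$

**Theorem 3.** For every $k\ge1$ there is $s=s(k)$ with the following property. If (T) holds and $|\mathbb Ee^{it\cdot X}|\le1-1/B$ for all $s$-sparse $t$ with $|t|\ge B$, then for every rectangle $A$,
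$$\Big|\mathbb P\big(\sqrt n(\bar X-\mu)\in A\big)-\sum_{r<k}n^{-r/2}\mathcal P_r\Phi_A(0)\Big|\le C\ell^Cn^{-k/2}.$$

**What is new.** To my knowledge, these are the first results for this problem with errors of smaller order than $n^{-1}$ when $d\gg n$. They also appear to be the first higher-order coverage results in this regime for Efron's resampling, studentized maxima, discrete data and singular covariances. For example, under (T) and (S), symmetric intervals have error $n^{-1}$ with Efron's bootstrap and $n^{-2}$ with the double bootstrap, up to logarithms.

**Limitations.** The power of $\ell$ is not computed, and the data are identically distributed. In both respects [11] gives more at its order. Monte Carlo error is ignored. In cases (b) and (c) the intervals are randomized: their centres move by $O_P(h_0\sqrt{\ell/n})$.

## 2. Conventions

Constants $c,C$ depend only on $k$ and $B$. We write $x=\tilde O(y)$ if $|x|\le C\ell^Cy$. The theorems are trivial unless $n$ is large and $\ell\le n^c$ for a small $c$ of our choice. We assume this, so each $\tilde O(1)$ below is smaller than any required fixed power of $n$.

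An event holds *with overwhelming probability* (w.o.p.) if it fails with probability at most $Ce^{-c\ell^2}$. Intersections of $(dn)^C$ such events hold w.o.p. By Markov's inequality, the conditional probability that such an event fails is w.o.p. at most $Ce^{-c\ell^2}$, with new constants.

Fix
$$K=2k,\quad q=36K,\quad\varepsilon=n^{-1/2},\quad\rho=n^{-1/36},\quad\tau=\rho^2,\quad\eta=\rho^3.$$
Thus $\rho^q=n^{-K}$. For a family $(e_j)$ write $e_J=\prod_{j\in J}e_j$. For commuting elements,
$$\prod_j(g_j+e_j)=\sum_{|J|<q}e_Jg_{J^c}+\sum_{|J|=q}e_J\prod_{j\notin J,\ j<\max J}g_j\prod_{j>\max J}(g_j+e_j).\tag{1}$$
To see this, group the subsets of size at least $q$ by their $q$ smallest elements.

**Samples.** Take $\mu=0$. In Sections 2–8, rename the smoothed data $X_1,\dots,X_n$, with law $P$ and covariance $\Sigma$, and let $Z\sim N(0,\Sigma)$. Then $P$ satisfies (T) with a larger constant, and
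$$t^\top\Sigma t\ge c\ell^{-C}|t|^2\quad\text{for $s$-sparse }t.\tag{2}$$
In case (a), this follows from $1-|\mathbb Ee^{it\cdot X}|^2\le\operatorname{Var}(t\cdot X)$ at $|t|=B$.

The data form the sample of *generation* 0, with *parent* $P$. If $Y'$ has generation $g<k$, then an $n$-sample from $Q=Q_r(Y')$, for any $r$, has generation $g+1$ and parent $Q$.

For a nonconstant monomial $\psi$ on $\mathbb R^d$, put $u_\psi(Q)=\int\psi\,d(Q-P)$. Define $u_\psi(Y)$ in the same way from the empirical law of $Y$. For $Y$ with parent $Q$, put
$$W_\psi=\sqrt n\,\big(u_\psi(Y)-u_\psi(Q)\big),\qquad S=(W_{x_1},\dots,W_{x_d}).$$
Only monomials of degree bounded in terms of $k$ will occur.

Call $Q$ *good* if $|u(Q)|_\infty=\tilde O(\varepsilon)$ and $\int e^{|x|_\infty/\Lambda}dQ\le2$ for some $\Lambda=\tilde O(1)$. The law $P$ is good.

Consider at most $n$ independent centred vectors $\xi_i$, of dimension at most $(dn)^C$, whose coordinates have $L^p$ norms at most $(\ell p)^C$ for all $p\ge2$. The Marcinkiewicz–Zygmund inequality with exponent $\max(p,\ell)$ gives
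$$\big\|\,|\varepsilon\textstyle\sum_i\xi_i|_\infty\big\|_p\le(\ell p)^{C'}.\tag{3}$$
Take $p=\ell^2$. A sample from a good parent then satisfies $|W|_\infty+\max_i|Y_i|_\infty=\tilde O(1)$ w.o.p. By induction on the generation, w.o.p. each parent is good and each sample has $|u(Y)|_\infty=\tilde O(\varepsilon)$.

**Polynomials.** We use polynomials in indeterminates $a,\varepsilon,u_\psi,w_\psi$, and abbreviate $w_{x_j}$ to $w_j$. Their coefficients may depend on $n$ and $P$. The indeterminate $\varepsilon$ is set to $n^{-1/2}$ only on evaluation.

A polynomial is *tame* if its degree, and the degrees of the $\psi$ involved, are bounded in terms of $k$ alone, and its coefficients have absolute sum $\tilde O(1)$. For families these bounds are uniform. Tameness is preserved by a bounded number of sums, products and substitutions. A tame polynomial is *small* if each of its monomials contains $a$, $\varepsilon$ or some $u_\psi$.

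All polynomial degrees below, and all orders of derivatives of $\Phi_A$, are bounded in terms of $k$ alone. We choose $s(k)$ larger than $q$ and all these orders.

## 3. Gaussian estimates

Let $A=\prod_j[b_j^-,b_j^+]$, with infinite endpoints allowed. Define the margins $D_j(x)=\min(x_j-b_j^-,\,b_j^+-x_j)$ and the sets
$$H_r(\omega)=\{x:\ \min_jD_j(x)\ge-\omega,\ \ \#\{j:D_j(x)\le\omega\}\ge r\}.$$

**Lemma 4.** For $1\le r<s$, uniformly in $A$ and $\omega>0$,
$$[\Phi_A]_r=\tilde O(1),\qquad\mathbb P(Z\in H_r(\omega))=\tilde O(\omega^r).$$
For $\Sigma=I$ these bounds hold for every fixed $r$.

The derivative bound for $\Sigma=I$ is due to [1, 3]. We use Nazarov's cone argument [14], which [7] extended to three derivatives.

*Proof.* We may assume $\Sigma$ is nonsingular. The general case follows by applying the result to $\Sigma+tI$ and letting $t\downarrow0$, using Arzelà–Ascoli for the derivatives.

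Let $\varphi$ and $\varphi_J$ be the densities of $Z$ and of the subvector $Z_J$. For $|J|=m\le s$ and a finite corner $y\in\prod_{j\in J}\{b_j^-,b_j^+\}$, put
$$f_{J,y}(x)=\int_{A_{J^c}}\varphi((y,z)-x)\,dz.$$
Thus $f_\emptyset=\Phi_A$ and $f_{J,y}(0)=\varphi_J(y)\,\mathbb P(Z_{J^c}\in A_{J^c}\mid Z_J=y)$.

*Face measures.* Let $\mathcal C_{J,y}$ consist of the points $v+\Sigma\lambda$, where $v$ is in the relatively open face of $A$ with $v_J=y$, and $\lambda$ is supported on $J$ with strictly outward signs. The projection of $v+\Sigma\lambda$ onto $A$ in the $\Sigma^{-1}$ metric is $v$. So these sets are disjoint. By Gaussian regression on $Z_J$,
$$\mathbb P(Z\in\mathcal C_{J,y})=f_{J,y}(0)\det\Sigma_{JJ}\int e^{-\lambda\cdot y-\lambda^\top\Sigma_{JJ}\lambda/2}\,d\lambda\ge c\ell^{-C}(1+|y|)^{-m}f_{J,y}(0),$$
where the integral is over the outward orthant. These probabilities sum to at most 1. There are at most $(2d)^m$ corners, and $f_{J,y}(0)\le\tilde O(1)e^{-c|y|^2}$. Splitting at $|y|=C\sqrt\ell$ gives, for each fixed $p$,
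$$\sum_{|J|=m,\,y}(1+|y|)^pf_{J,y}(0)=\tilde O(1).\tag{4}$$

*Derivatives.* For $i\notin J$,
$$\partial_if_{J,y}=f_{J\cup i,(y,b_i^-)}-f_{J\cup i,(y,b_i^+)},$$
where a term with an infinite endpoint is zero. The identity $\Sigma\nabla\varphi(v)=-v\varphi(v)$ gives
$$\nabla_Jf_{J,y}=\Sigma_{JJ}^{-1}\big((y-x_J)f_{J,y}-\Sigma_{JJ^c}\nabla_{J^c}f_{J,y}\big).$$
Set $M(r,m,p)=\sum_{|J|=m,\,y}(1+|y-x_J|)^p\|\nabla^rf_{J,y}(x)\|_1$. Differentiating both identities $r$ times and using (2),
$$M(r+1,m,p)\le\tilde O(1)\big(M(r,m+1,p)+M(r,m,p+1)+rM(r-1,m,p)\big).$$
By (4) for $A-x$ and induction on $r$, we get $M(r,m,p)=\tilde O(1)$ whenever $r+m\le s$. Take $m=p=0$.

*Anti-concentration.* On $H_r(\omega)$, the $r$ smallest margins $t_1\le\dots\le t_r$ lie in $[-\omega,\omega]$. Their joint density is
$$\sum\varphi_J(y)\,\mathbb P\big(D_j(Z)\ge t_r\ \ \forall j\notin J\mid Z_J=y\big).$$
The sum is over ordered tuples $J=(j_1,\dots,j_r)$ and points $y$ with margins $t_1,\dots,t_r$.

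Colour the coordinates independently and uniformly with colours $\operatorname{col}(j)\in\{1,\dots,r\}$. Form the rectangle $\{x:D_j(x)\ge t_{\operatorname{col}(j)}\ \forall j\}$. With probability $r^{-r}$, each $j_i$ has colour $i$. In that case the summand is at most the corresponding face measure of this rectangle. Averaging (4) over colourings bounds the density by $\tilde O(1)$. ∎

## 4. Expansion for smooth functions

Let $\boldsymbol\psi$ list all nonconstant monomials up to some bounded degree, starting with $x_1,\dots,x_d$. Let $\Gamma=\operatorname{Cov}_P\boldsymbol\psi$ and $\mathbf Z\sim N(0,\Gamma)$, with first $d$ coordinates $Z$. Let $\xi$ be the centred version of $\boldsymbol\psi(X)$ for $X\sim Q$, independent of $\mathbf Z$. Put
$$m_r(u)=\mathbb E(\xi+i\mathbf Z)^{\otimes r}/r!.$$
Its entries are real tame polynomials in $u=u(Q)$. Also $m_1=0$ and $m_2(0)=0$. Define operators acting on functions of $w$:
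$$\mathcal D=\sum_{r=2}^q\varepsilon^{r-2}m_r(u)\cdot\nabla^r,\qquad\mathcal L=\sum_{r<q}\frac{\prod_{j<r}(1-j\varepsilon^2)}{r!}\,\mathcal D^r.$$
Call $f$ *regular* if $\|\nabla^rf(w)\|_1\le\tilde O(\eta^{-r})(1+|w|_\infty)^C$ for $0\le r\le2q^2$.

**Lemma 5.** For good $Q$ and regular $f$, $\ \mathbb E[f(W)\mid Q]=\mathbb E\mathcal Lf(\mathbf Z)+\tilde O(n^{-K})$.

*Proof.* We use Bergström's expansion [4]. Let $Uf=\mathbb Ef(\cdot+\varepsilon\xi)$ and $Vf=\mathbb Ef(\cdot+\varepsilon\mathbf Z)$. Say that an operator *gains* $\delta$ if it multiplies the regularity bounds by $\tilde O(\delta)$, at the cost of at most $q+1$ derivatives.

By (3), $U^iV^j$ preserves regularity uniformly for $i+j\le n$. Since $m_2(u)=\tilde O(\varepsilon)$ entrywise, $\mathcal D$ gains $\varepsilon\eta^{-3}=n^{-1/4}$.

Expand $U$, $V$ and $\varepsilon^2V\mathcal D$ by Taylor's theorem, with remainders involving derivatives of order $q+1$. The formal identity
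$$\mathbb Ee^{\varepsilon\xi\cdot z}=\mathbb Ee^{\varepsilon\mathbf Z\cdot z}\;\mathbb Ee^{\varepsilon(\xi+i\mathbf Z)\cdot z}$$
shows that the polynomial terms of $U-V-\varepsilon^2V\mathcal D$ cancel. Hence $n(U-V)=V\mathcal D+\mathcal R$, where $\mathcal R$ gains $n(\varepsilon/\eta)^{q+1}\le n^{-K}$.

Apply (1) to $U^nf(0)$, with $g_j=V$ and $e_j=U-V$. The remainder has $\binom nq$ terms of size $\tilde O(n^{-q-q/4})$. The main terms equal $\sum_{r<q}\binom nrn^{-r}V^n\mathcal D^rf(0)+\tilde O(n^{-K})$, which is the claim. ∎

## 5. High frequencies at every resampling level

**Lemma 6.** Let $\delta=c\ell^2/n$ and $X\sim P$. For $q$-sparse $t$ with $|t|\ge\varepsilon/(2\tau)$,
$$|\mathbb Ee^{it\cdot X}f(X)|\le(1-\delta)[f]_0+\tilde O(\delta)\Big(\frac{[f]_1}{|t|}+\frac{[f]_2}{1+|t|^2}\Big).$$

*Proof.* It suffices to prove this with some $\delta'\in[\delta,1]$, and then average with the trivial bound $[f]_0$. By conditioning, it also suffices to prove it for an independent summand $V$ of $X$. Bounding the covariance of $e^{it\cdot V}$ and $f(V)$ gives
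$$|\mathbb Ee^{it\cdot V}f(V)|\le|\mathbb Ee^{it\cdot V}|\,[f]_0+\min\big(1,\operatorname{Var}(t\cdot V)\big)^{1/2}\big(\mathbb E|V|_\infty^2\big)^{1/2}[f]_1.\tag{5}$$

In case (a), let $V$ be the unsmoothed observation and $\phi$ its characteristic function. For $|t|\ge B$ use (S). For $|t|<B$, iterating $1-|\phi(2t)|^2\le4(1-|\phi(t)|^2)$ gives $|\phi(t)|\le1-c|t|^2$. So (5) applies with $\delta'=c|t|^2\ge\delta$.

In case (b), Taylor's theorem gives the same bound on $\phi$ for $|t|\le c_0$, where $c_0$ is a small constant.

In case (b) with $|t|>c_0$, and in case (c), take $V\sim N(0,h^2I)$ with $h=\min(h_0,1/|t|)$. Then (5) applies with $\delta'=h^2|t|^2/4\ge\delta$. ∎

For a rectangle $A$, define
$$z_j=e^{(x_j-b_j^+)/\rho}+e^{(b_j^--x_j)/\rho},\qquad g_j=e^{-z_j}.$$
For any $t>0$, the quantity $\sum_rt^r\|\nabla^rf(x)\|_1/r!$ is submultiplicative in $f$. For $t=\rho/3$ and $f=z_j-z_j(x)$, it is at most $z_j(x)/2$. Therefore
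$$\sum_r(\rho/3)^r\|\nabla^rg_j(x)\|_1/r!\le e^{-z_j(x)/2},\qquad[g_I]_r\le r!\,(3/\rho)^r\quad\text{for all sets $I$ and all }r.\tag{6}$$

From now until the end of Section 7, $Y$ is a sample of any generation, with parent $Q$. We fix small polynomials $\theta=(\theta_1,\dots,\theta_d)$ and a deterministic $a=\tilde O(\varepsilon)$, and set
$$T=S-\theta(a,u(Q),\varepsilon,W).$$

The parent $Q$ may be discrete. The next lemma obtains cancellation from the original data instead, by comparing two resamples.

**Lemma 7.** Uniformly over rectangles, sets $I$, and $q$-sparse $\xi\in\mathbb R^d$ with $|\xi|\ge1/(2\tau)$,
$$\mathbb E\,\big|\mathbb E[e^{i\xi\cdot T}g_I(T)\mid Q]\big|\le Ce^{-c\ell^2}.$$

*Proof.* Suppose first that $Y$ has positive generation. Draw a second sample $Y^\dagger$ from $Q$, conditionally independent of $Y$. The second moment of the conditional expectation is
$$\mathbb E\big[e^{i\xi\cdot(S-S^\dagger)}\,e^{-i\xi\cdot(\theta-\theta^\dagger)}g_I(T)g_I(T^\dagger)\big].\tag{7}$$

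*Step 1: condition on the resampling.* Let $\mathcal G$ be generated by all resampling indices and all resampling noise leading to $Y$ and $Y^\dagger$. It is independent of the data. Let $n_i$ and $n_i^\dagger$ count the descendants of $X_i$ in the two samples. The following $\mathcal G$-measurable events hold w.o.p.

* All noise coordinates are $\tilde O(1)$, and each $X_i$ has $\tilde O(1)$ descendants in each sample. Indeed, w.o.p. no point is drawn more than $\ell^2$ times in one step.
* At least $cn$ indices satisfy $n_i=1$ and $n_i^\dagger=0$.

For the second event, a given point is drawn exactly once with probability at least $1/e$, and is missed with probability at least $1/4$. Changing one draw changes the relevant count by at most 2. By the bounded differences inequality, a fixed positive fraction of the sole descendants therefore remain sole descendants at each step, and are missed by $Y^\dagger$ at the last step, except with probability $Ce^{-cn}$.

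Condition on $\mathcal G$ within these events. Then $S-S^\dagger=\varepsilon\sum_i(n_i-n_i^\dagger)X_i+\text{const}$. Moreover,
$$v:=\sqrt n\,\big(u(Q),u(Y),u(Y^\dagger)\big)=\sum_i\phi_i(X_i),$$
where the components of $\phi_i$ are polynomials of bounded degree with absolute coefficient sum $\tilde O(\varepsilon)$. The components of $T$, $T^\dagger$, $\theta/\varepsilon$ and $\theta^\dagger/\varepsilon$ are polynomials in $v$ of bounded degree with absolute coefficient sum $\tilde O(1)$.

*Step 2: truncate.* Choose $\Lambda=\tilde O(1)$ such that $|v|_\infty\le\Lambda$ and $\max_i|X_i|_\infty\le\Lambda$ w.o.p. Let $p=\lceil\ell^2\rceil$. Clip the identity function to $[-\Lambda-1,\Lambda+1]$, and convolve it with $p+2$ uniform densities on $[-\frac1{p+2},\frac1{p+2}]$. The result $\chi$ is the identity on $[-\Lambda,\Lambda]$, and $|\chi^{(r)}|\le(p+2)^r$ for $1\le r\le p+1$. We apply $\chi$ coordinatewise.

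Replace $\phi_i$ by $\phi_i\circ\chi$, so that $[\phi_i]_1+[\phi_i]_2=\tilde O(\varepsilon)$. Let $\Psi(v)$ be the product of the last three factors in (7), evaluated at $\chi(v)$. These changes alter (7) by at most $Ce^{-c\ell^2}$.

Write $\Psi=\Psi_0\circ\Theta$, where $\Theta=(\xi\cdot(\theta-\theta^\dagger),\,T/\rho,\,T^\dagger/\rho)\circ\chi$. For $1\le r\le p+1$, (6) gives $[\Psi_0]_r\le(Cr)^r$, and we have $[\Theta]_r\le(\rho^{-1}+\varepsilon|\xi|)\ell^{Cr}$. Faà di Bruno's formula has at most $r^r$ terms. Hence
$$[\Psi]_r\le L^r\quad(0\le r\le p+1),\qquad L=\ell^C(\rho^{-1}+\varepsilon|\xi|).$$
Note that $L/|\xi|=\tilde O(\rho)$.

*Step 3: integrate out the observations.* Define
$$U_i\Psi(v)=\mathbb E\,e^{\mathrm i\varepsilon(n_i-n_i^\dagger)\xi\cdot X}\,\Psi(v+\phi_i(X)),\qquad X\sim P.$$
We must bound $U_1\cdots U_n\Psi(0)$. These operators commute with each other and with derivatives, and they do not increase any $[\cdot]_r$.

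Let $\mathsf a_r=[\Psi']_r/L^r$, where $\Psi'$ is the function obtained so far. Take an index with $n_i-n_i^\dagger=1$. Apply Lemma 6 with $t=\varepsilon\xi$ and $f(x)=\mathsf b\cdot\nabla^r\Psi'(v+\phi_i(x))$, where $\mathsf b$ is any tensor with entries of modulus at most 1. Here
$$[f]_0\le L^r\mathsf a_r,\qquad[f]_1\le\tilde O(\varepsilon)L^{r+1}\mathsf a_{r+1},\qquad[f]_2\le\tilde O(\varepsilon)L^{r+1}\mathsf a_{r+1}+\tilde O(\varepsilon^2)L^{r+2}\mathsf a_{r+2}.$$
Since $\varepsilon L/|t|=\tilde O(\rho)$, applying $U_i$ gives
$$\mathsf a_r^{\rm new}\le(1-\delta)\mathsf a_r+\tfrac\delta4\max(\mathsf a_{r+1},\mathsf a_{r+2}),\qquad r<p.\tag{8}$$
Initially every $\mathsf a_r\le1$. By induction, after $m$ such steps,
$$\mathsf a_r\le(1-\delta/2)^m+2^{r-p}\qquad(r\le p+1),$$
the cases $r\ge p$ being trivial. With $m\ge cn$ and $\delta=c\ell^2/n$, we obtain $\mathsf a_0\le Ce^{-c\ell^2}$. This bounds (7).

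For generation 0, apply Steps 2 and 3 directly to $\mathbb Ee^{i\xi\cdot T}g_I(T)$, with $n_i=1$ and no second sample. ∎

## 6. Replacing the indicator by a smooth function

Let $N$ be a standard Gaussian vector. Define
$$\mathcal Sf(x)=\sum_{j=1}^q(-1)^{j-1}\binom qj\mathbb Ef(x+j\eta N),\qquad F_A=\mathcal S1_A.$$
Lemma 4 with $\Sigma=I$ gives $[F_A]_r=\tilde O(\eta^{-r})$ for each fixed $r$. Since $f-\mathcal Sf$ is an average of $q$-th finite differences,
$$[f-\mathcal Sf]_r\le\tilde O(\eta^q)[f]_{r+q}.\tag{9}$$

**Proposition 8.** Let $\Delta\ge n^{-K}$, and suppose $|T'-T|_\infty=\tilde O(\Delta/n)$ w.o.p. Then for each rectangle $A$, w.o.p.,
$$\mathbb P(T'\in A\mid Q)=\mathbb E[F_A(T)\mid Q]+\tilde O(\Delta).$$

*Proof.* Put $\zeta=n^{-K-1}$ and $T^\circ=T+\zeta N'$, with $N'$ an independent standard Gaussian vector. We use the submultiplicative local norm
$$\|f\|_x=\sum_{r\le2q^2}\tau^r\|\nabla^rf(x)\|_1/r!.$$
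Let $y_j=\min(1,z_j(x))$. By (6) and the exponential series,
$$\|g_j\|_x\le e^{-z_j(x)/2},\qquad\|1-g_j\|_x\le Cy_j.\tag{10}$$
Also,
$$\sum_{|J|<q}y_J\prod_{j\notin J}e^{-y_j/2}\le e^{q/2}\Big(1+\sum_jy_j\Big)^qe^{-\sum_jy_j/2}\le C.\tag{11}$$

Let $e_j=1_{[b_j^-,b_j^+]}-g_j$. From $e^{-D_j/\rho}\le z_j\le2e^{-D_j/\rho}$ we get $|e_j|\le2e^{-|D_j|/\rho}\le2y_j$. By (11), the function
$$F_0=\sum_{|J|<q}e_Jg_{J^c}$$
is bounded by $C$. Each of its terms is nonsmooth in fewer than $q$ coordinates.

*Step 1: replace $1_A$ by $F_0$.* Let $\omega=\rho\ell^2$. Outside $H_q(\omega)$, either some margin is below $-\omega$, or every $q$-set contains an index with margin above $\omega$. Either way, each remainder term in (1) has a factor of size at most $2e^{-\ell^2}$. Thus
$$|1_A-F_0|\le C1_{H_q(\omega)}+Ce^{-c\ell^2}.$$
Since $|T^\circ-S|_\infty\le\omega$ w.o.p., we need to show that, for good $Q$,
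$$\mathbb P(S\in H_q(2\omega)\mid Q)=\tilde O(n^{-K}).\tag{12}$$

Let $g_j^\pm=\exp(-e^{\mp3\ell^2}z_j)$, and set
$$M=\Big(\prod_jg_j^+\Big)\Big(1-\sum_{|J|<q}(1-g^-)_J\,g^-_{J^c}\Big).$$
The second factor is the probability of at least $q$ successes in independent trials with success probabilities $1-g_j^-$. So $M\ge0$ everywhere, and $M\ge1/2$ on $H_q(2\omega)$.

The bounds (10) and (11) apply to $g^\pm$, with $z_j$ rescaled. So both factors have local norm at most $C$, and $M$ is regular. Now let $x\notin H_q(4\omega)$.

* If some $D_j(x)<-4\omega$, the first factor has local norm at most $\exp(-e^{\ell^2}/2)$.
* Otherwise every $q$-set contains an index with $\|1-g_j^-\|_x\le Ce^{-\ell^2}$. The second factor is the remainder in (1) for $\prod_j(g_j^-+(1-g_j^-))$, so its local norm is at most $Cd^qe^{-\ell^2}$.

Hence $\|M\|_x\le C1_{H_q(4\omega)}(x)+Ce^{-c\ell^2}$. The coefficients of order $r$ in $\mathcal D$ are at most $\tau^r$, so $|\mathcal LM(x)|\le C\|M\|_x$. Lemmas 4 and 5 give $\mathbb E[M(S)\mid Q]=\tilde O(\omega^q+n^{-K})$, which proves (12).

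*Step 2: remove the high frequencies.* Let
$$\kappa(t)=e^{-t^2/(2\ell^2)}\frac{\sin t}{\pi t}.$$
Its Fourier transform is $1_{[-1,1]}$ convolved with $N(0,\ell^{-2})$. So $0\le\hat\kappa\le1$, and $1-\hat\kappa\le2e^{-\ell^2/8}$ on $[-\frac12,\frac12]$. Define
$$\tilde e_j(x_j)=\int e_j(x_j-\tau t)\kappa(t)\,dt,\qquad F_1=\sum_{|J|<q}\tilde e_Jg_{J^c}.$$
The margins are 1-Lipschitz, and $\int e^{\tau|t|/\rho}|\kappa^{(r)}(t)|\,dt=\tilde O(1)$ for fixed $r$. So $\|\tilde e_j\|_x\le\tilde O(1)y_j$. By (10) and (11), $\|F_1\|_x=\tilde O(1)$. In particular $[F_1]_q=\tilde O(\tau^{-q})$.

By Fourier inversion, $\mathbb E[((e_J-\tilde e_J)g_{J^c})(T^\circ)\mid Q]$ equals
$$\int_{\mathbb R^J}\widehat{e_J}(\xi)\Big(1-\prod_{j\in J}\hat\kappa(\tau\xi_j)\Big)e^{-\zeta^2|\xi|^2/2}\;\mathbb E\big[e^{i\xi\cdot T}g_{J^c}(T+\zeta N')\mid Q\big]\frac{d\xi}{(2\pi)^{|J|}}.$$
Here $|\widehat{e_J}|\le C$, and the Gaussian factor has integral at most $C\zeta^{-q}$. For $|\xi|\le1/(2\tau)$, the factor in parentheses is at most $Ce^{-\ell^2/8}$. For larger $\xi$, apply Lemma 7 conditionally on $N'$, which only translates the rectangle. Summing over the at most $(d+1)^q$ sets $J$ gives
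$$\mathbb E\big|\mathbb E[(F_0-F_1)(T^\circ)\mid Q]\big|\le Ce^{-c\ell^2}.$$
Together with Step 1, this shows
$$\mathbb E[(1_A-F_1)(T^\circ)\mid Q]=\tilde O(n^{-K})\quad\text{w.o.p.}\tag{13}$$

*Step 3: replace $F_1$ by $F_A$.* The construction of $F_1$ commutes with translations. So (13) holds for each translate, with the same constants. Its left side is always $\tilde O(1)$, so the expected excess of its modulus over the stated bound is at most $Ce^{-c\ell^2}$. Averaging over translates and applying Markov's inequality gives
$$\mathbb E[(F_A-\mathcal SF_1)(T^\circ)\mid Q]=\tilde O(n^{-K})\quad\text{w.o.p.}$$
By (9), $[F_1-\mathcal SF_1]_0=\tilde O((\eta/\tau)^q)=\tilde O(n^{-K})$. Hence, w.o.p.,
$$\mathbb P(T^\circ\in A\mid Q)=\mathbb E[F_A(T^\circ)\mid Q]+\tilde O(n^{-K}).\tag{14}$$

*Step 4: pass to $T'$.* W.o.p. $|T'-T^\circ|_\infty\le b$ for some $b=\tilde O(\Delta/n)$. Apply (14) to the rectangles $A^\pm=\{\min_jD_j\ge\mp b\}$. On that event, $T^\circ\in A^-$ implies $T'\in A$, which implies $T^\circ\in A^+$. Lemma 4 with $\Sigma=I$ and $r=1$ gives $[F_{A^\pm}-F_A]_0=\tilde O(b/\eta)$. Finally $[F_A]_1=\tilde O(1/\eta)$, so replacing $T^\circ$ by $T$ costs $\tilde O(\zeta/\eta)$. ∎

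## 7. Coverage probabilities are nearly polynomials

**Proposition 9.** Fix $A$. To each small $\theta$ one can associate a tame polynomial $\mathcal E(\theta)$ in $(a,u,\varepsilon)$ such that, in the setting of Proposition 8, w.o.p.,
$$\mathbb P(T'\in A\mid Q)=\mathcal E(\theta)(a,u(Q),\varepsilon)+\tilde O(\Delta).$$
The polynomial is the same for all generations, and it has the following properties.

1. $\mathcal E$ commutes with substituting a small polynomial $\lambda(a,u,\varepsilon)$ for $a$.
2. If $\theta\equiv\theta'$ modulo an ideal generated by monomials in $(a,u,\varepsilon)$, then $\mathcal E(\theta)\equiv\mathcal E(\theta')$ modulo that ideal.
3. If $A=-A$ and $\theta$ is odd under $(\varepsilon,w)\mapsto(-\varepsilon,-w)$, then $\mathcal E(\theta)$ is even in $\varepsilon$.
4. Suppose $\theta_j(a,0,0,w)=a(b_j+b'w_j)+O(a^2)$. Then
$$\mathcal E(\theta)(a,0,0)=\Phi_A(0)-a\big(b\cdot\nabla\Phi_A(0)+b'\,\Sigma\cdot\nabla^2\Phi_A(0)\big)+O(a^2).$$

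*Proof.* Take $\boldsymbol\psi$ long enough to include every $w$-variable of $\theta$. Enlarging it does not affect the construction. Put
$$f(w)=\sum_{r<q}\frac{(-1)^r}{r!}\,\theta^{\otimes r}\cdot\nabla^rF_A(w_1,\dots,w_d).$$
For good $Q$, this function is regular, and $\mathbb E[|F_A(T)-f(W)|\mid Q]=\tilde O((\varepsilon/\eta)^q)$. By Lemma 5 and Proposition 8, it remains to evaluate $\mathbb E\mathcal Lf(\mathbf Z)$.

Consider expressions $\sum_rp_r\cdot\nabla^rF_A$, with boundedly many $r$, where each $p_r$ is a tensor of tame polynomials. The function $f$ has this form. For a polynomial $p$, the absolute coefficient sums of all entries of $\nabla_w^mp$ total at most $(\deg p)^m$ times that of $p$. By Leibniz's rule, $\mathcal Lf$ therefore has the same form.

Gaussian integration by parts gives, for smooth $h$ on $\mathbb R^d$ with bounded derivatives,
$$\mathbb E\,p(\mathbf Z)h(Z)=\sum_m\frac1{m!}\sum_{\psi_1,\dots,\psi_m}\ \sum_{j_1,\dots,j_m}\mathbb E[\partial_{\psi_1\cdots\psi_m}p(\mathbf Z)]\;\Gamma_{\psi_1j_1}\cdots\Gamma_{\psi_mj_m}\;\mathbb E[\partial_{j_1\cdots j_m}h(Z)].\tag{15}$$
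The entries of $\Gamma$ are bounded. So
$$\mathbb E\mathcal Lf(\mathbf Z)=\sum_r\bar p_r(a,u,\varepsilon)\cdot\mathbb E\nabla^rF_A(Z),$$
where the tensors $\bar p_r$ have tame entries. Now $\mathbb E\nabla^rF_A(Z)=\nabla^r\mathcal S\Phi_A(0)$. By (9) and Lemma 4, this is within $\tilde O(\eta^q)$ of $\nabla^r\Phi_A(0)$ in $\|\cdot\|_1$. Define
$$\mathcal E(\theta)=\sum_r\bar p_r\cdot\nabla^r\Phi_A(0).$$
It is tame by Lemma 4, and it satisfies the stated approximation.

The passage from the coefficients of $f$ to $\mathcal E(\theta)$ is linear over the polynomials in $(a,u,\varepsilon)$, and does not otherwise involve $a$. This gives properties 1 and 2.

For property 3, add the degree in $\varepsilon$, the degree in $w$, and the order of the derivative of $F_A$. This sum is even in every term of $f$, and both $\mathcal L$ and (15) preserve its parity. The odd derivatives of $\Phi_A$ vanish at 0, so only even powers of $\varepsilon$ remain.

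Property 4 follows from (15), because $\mathcal L$ is the identity at $u=\varepsilon=0$. ∎

## 8. Proof of Theorem 1

### Setup

Put $\sigma_j=\Sigma_{jj}^{1/2}$ in the studentized case, and $\sigma_j=1$ otherwise. Let $G$ be the distribution function of $\max_jZ_j/\sigma_j$ if $\nu=1$, and of $\max_j|Z_j|/\sigma_j$ if $\nu=2$. Let $G(t_0)=\alpha$ and $G(t_1)=(1+\alpha)/2$. Then $-C\le t_0<t_1\le C\sqrt\ell$, and $t_0\ge c$ if $\nu=2$.

By Prékopa's theorem, $G$ is log-concave. So its left derivative $\dot G$ at $t_0$ satisfies
$$\dot G\ge\frac{\alpha}{t_1-t_0}\log\frac{1+\alpha}{2\alpha}\ge c\ell^{-1/2}.$$
Take $A=\prod_j(-\infty,\sigma_jt_0]$ if $\nu=1$, and $A=\prod_j[-\sigma_jt_0,\sigma_jt_0]$ if $\nu=2$.

Introduce $c_0(\beta;y)=t_0+(\beta-\alpha)/\dot G$ for $\beta\in\mathbb R$. For $r\ge0$ set
$$\pi_r(\beta;Q)=\mathbb P_Q\big(R(Y^*,\operatorname{mean}Q)\le c_r(\beta;Y^*)\big).$$
Then, with generalized inverses, for all $r\ge0$,
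$$c_{r+1}(\beta;y)=c_r\big(\pi_r^{-1}(\beta;Q_{r+1}(y));\,y\big).\tag{16}$$

W.o.p. we have $\hat\sigma_j^2=\sigma_j^2+v_j(u(Y))$, where $v_j(u)=u_{x_j^2}-u_{x_j}^2$ in the studentized case and $v_j=0$ otherwise. Let $p_j(v,z)$ be the Taylor polynomial of degree $2K+1$ at the origin of
$$\sqrt{\sigma_j^2+v}\,(t_0+z)-\sigma_jt_0\quad(\nu=1),\qquad1-\frac{\sigma_jt_0}{\sqrt{\sigma_j^2+v}\,(t_0+z)}\quad(\nu=2).$$
For a small polynomial $z$, define small polynomials
$$\theta_j[z]=w_j^{\nu-1}\,p_j\big(v_j(u+\varepsilon w),z\big).$$
With the exact functions in place of $p_j$, and $v,z$ near zero, the event $R\le t_0+z$ is exactly the event $S-\theta[z]\in A$.

Let $\mathcal I_m$ be the ideal generated by $\varepsilon^m$ and all monomials of degree $2K$ in $(a,u,\varepsilon)$.

### The induction

We construct small polynomials $\gamma_r(a,u,\varepsilon)$ for $0\le r\le k$, even in $\varepsilon$ if $\nu=2$, with the following properties.

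**(I)** For each sample $Y$ of generation at most $k-r$ and each deterministic $a=\tilde O(\varepsilon)$, w.o.p.,
$$c_r(\alpha+a;Y)=t_0+\gamma_r(a,u(Y),\varepsilon)+\tilde O(n^{r-1-K}).$$

**(II)** The polynomial $\Pi_r=\mathcal E\big(\theta[\gamma_r(a,u+\varepsilon w,\varepsilon)]\big)$ has the form $\alpha+a+E_r$. Here $E_r\in\mathcal I_{\nu r}$, and the coefficients of $1$ and of $a$ in $E_r$ vanish.

If $\nu=2$, property 3 shows that $\Pi_r$ is even in $\varepsilon$. By Proposition 9 with $\Delta=n^{r-K}$, (I) implies that, w.o.p.,
$$\pi_r(\alpha+a;Q)=\Pi_r(a,u(Q),\varepsilon)+\tilde O(n^{r-K})\tag{17}$$
for the parent $Q$ of any such sample.

The left sides of (I) and (17) are monotone in $a$, and the polynomials are $\tilde O(1)$-Lipschitz. A union bound over a grid of mesh $n^{-K-1}$ therefore makes both statements simultaneous over any given range $|a|\le\tilde O(\varepsilon)$.

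*Base case.* Take $\gamma_0=a/\dot G$, so that (I) is exact. The ideal $\mathcal I_0$ contains every polynomial, and $\Phi_A(0)=\alpha$. It remains to check that the coefficient of $a$ in $\Pi_0$ is 1.

* If $\nu=1$, then $G(t)=\Phi_A(-(t-t_0)\sigma)$, so $\dot G=-\sigma\cdot\nabla\Phi_A(0)$. Use property 4 with $b=\sigma/\dot G$ and $b'=0$.
* If $\nu=2$, then $G(t)=\mathbb E\Phi_A\big((t_0^2/t^2-1)^{1/2}Z\big)$ for $0<t<t_0$, so $\dot G=-\Sigma\cdot\nabla^2\Phi_A(0)/t_0$. Use property 4 with $b=0$ and $b'=1/(t_0\dot G)$.

*Inductive step for (I).* Let $r<k$. Start from $\lambda=a$ and iterate $\lambda\mapsto a-E_r(\lambda,u,\varepsilon)$ a total of $2K$ times. Neither $E_r$ nor $\partial_aE_r$ has a constant term. So the lowest degree in the difference of successive iterates rises at each step. We obtain a small polynomial $\lambda(a,u,\varepsilon)$, even in $\varepsilon$ if $\nu=2$, with
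$$\lambda-a\in\mathcal I_{\nu r},\qquad\Pi_r(\lambda,u,\varepsilon)=\alpha+a+(\text{terms of degree}\ge2K).\tag{18}$$

Let $Y$ have generation at most $k-r-1$, and let $Q=Q_{r+1}(Y)$. For arguments of size $\tilde O(\varepsilon)$ we have $\partial_a\Pi_r=1+\tilde O(\varepsilon)$. So (17), (18) and the monotonicity of $\pi_r$ give, w.o.p.,
$$\pi_r^{-1}(\alpha+a;Q)=\alpha+\lambda(a,u(Q),\varepsilon)+\tilde O(n^{r-K}).$$

Write $h_{r+1}^2=(nh_{r+1}^2)\varepsilon^2$, and treat $nh_{r+1}^2=\tilde O(1)$ as a coefficient. Expanding the Gaussian convolution gives $u(Q)=\tilde u(u(Y),\varepsilon)$. Here $\tilde u$ is tame and even in $\varepsilon$, and $\tilde u-u$ is divisible by $\varepsilon^2$. By (16), property (I) holds at level $r+1$ with
$$\gamma_{r+1}(a,u,\varepsilon)=\gamma_r\big(\lambda(a,\tilde u(u,\varepsilon),\varepsilon),\,u,\,\varepsilon\big).$$

*Inductive step for (II).* Compare the two thresholds
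$$z=\gamma_r\big(\lambda(a,u,\varepsilon),\,u+\varepsilon w,\,\varepsilon\big),\qquad z'=\gamma_r\big(\lambda(a,\tilde u(u+\varepsilon w,\varepsilon),\varepsilon),\,u+\varepsilon w,\,\varepsilon\big).$$
The first is calibrated with the true parent, and the second with its bootstrap estimate. By property 1, $\mathcal E(\theta[z])=\Pi_r(\lambda,u,\varepsilon)$. By definition, $\mathcal E(\theta[z'])=\Pi_{r+1}$.

We have $\lambda-a\in\mathcal I_{\nu r}$, and $\tilde u(u+\varepsilon w,\varepsilon)-u$ is divisible by $\varepsilon$. Hence $z'-z\in\mathcal I_{\nu r+1}$. Property 2 and (18) give
$$\Pi_{r+1}-\alpha-a\in\mathcal I_{\nu r+1}.$$
If $\nu=2$, this polynomial is even in $\varepsilon$, so it lies in $\mathcal I_{2r+2}$. In both cases its coefficients of $1$ and $a$ vanish. This proves (II) at level $r+1$.

### Conclusion

Apply (17) with $r=k$, $a=0$ and the nonrandom parent $Q=P$. Since $u(P)=0$ and $K=2k$,
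$$\pi_k(\alpha;P)=\alpha+E_k(0,0,\varepsilon)+\tilde O(n^{-k})=\alpha+\tilde O(n^{-\nu k/2}).$$
This is the coverage probability in Theorem 1. Property (I) also gives $c_k(\alpha;Y)=t_0+\tilde O(\varepsilon)$ w.o.p. ∎

## 9. Remaining proofs

**Proof of Theorem 3.** Take $h_0=0$, $Q=P$ and $\theta=0$. Cramér's condition implies (2), as before. Condition (S) was used elsewhere only to obtain (8).

For $|t|<B$, the proof of Lemma 6 needs only Cramér's condition. For $|t|\ge B$, (5) gives
$$|\mathbb Ee^{it\cdot X}f(X)|\le(1-1/B)[f]_0+\tilde O(1)[f]_1.$$
Since $\theta=0$, we may take $L=\ell^C/\rho$ in Lemma 7. Then $\varepsilon L$ is polynomially small, and (8) holds with $\delta=1/B$.

Proposition 9 therefore gives $\mathbb P(S\in A)=\mathcal L\Phi_A(0)+\tilde O(n^{-K})$, with $\boldsymbol\psi(x)=x$ and $u=0$. Now $\mathcal D$ is divisible by $\varepsilon$. By the binomial series, modulo $\varepsilon^{q-1}$,
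$$\mathcal L\equiv\Big(\sum_{r\ge0}\varepsilon^rm_r(0)\cdot\nabla^r\Big)^{1/\varepsilon^2}=\sum_{r\ge0}\varepsilon^r\mathcal P_r.$$
By Lemma 4, the terms of $\mathcal L\Phi_A(0)$ of degree at least $k$ in $\varepsilon$ total $\tilde O(\varepsilon^k)$. Rectangles that are not closed follow by monotone approximation. ∎

**Proof of Proposition 2.** Take $\mu=0$, and let $t$ be $s$-sparse with $|t|\ge1$.

(1) Put $b=t^\top\mathsf K(X)t/|t|^2$. Then $\mathbb Eb=\operatorname{Var}(t\cdot X)/|t|^2\ge c$ and $\mathbb Eb^2\le C$. Apply the Stein identity to $h(x)=e^{it\cdot x}f(x)$. Since $\mathbb E|X|_\infty+\mathbb E\max_{i,j}|\mathsf K_{ij}|\le C\ell^2$, this gives
$$|\mathbb E\,b\,e^{it\cdot X}f(X)|\le C[f]_0/|t|+C\ell^2\big([f]_1/|t|+[f]_2/|t|^2\big).$$
For a small constant $c_1>0$,
$$\mathbb E|1-c_1b|\le(1-2c_1\mathbb Eb+c_1^2\mathbb Eb^2)^{1/2}\le1-c_2$$
with $c_2>0$. Splitting $1=(1-c_1b)+c_1b$ gives (S) once $|t|$ exceeds a large constant.

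(2) Choose $j$ with $|t_j|\ge|t|/\sqrt s$. Integrating by parts in $U$ gives
$$|\mathbb Ee^{it\cdot X}f(X)|\le(1-p)[f]_0+\sqrt s\,\big([f]_0+[f]_1\big)/|t|,$$
which implies (S) for large $|t|$. ∎

For the classical fixed-dimensional theory, see [8]. The device of adding small noise to lattice data, used in case (b), appears in Lahiri [12].

## References

1. N. H. Anderson, P. Hall and D. M. Titterington. Edgeworth expansions in very-high-dimensional problems. *J. Statist. Plann. Inference* 70 (1998).
2. R. Beran. Prepivoting to reduce level error of confidence sets. *Biometrika* 74 (1987).
3. V. Bentkus. Smooth approximations of the norm and differentiable functions with bounded support in Banach space $\ell_\infty^k$. *Lithuanian Math. J.* 30 (1990).
4. H. Bergström. On asymptotic expansions of probability functions. *Skand. Aktuarietidskr.* 34 (1951).
5. V. Chernozhukov, D. Chetverikov and K. Kato. Gaussian approximations and multiplier bootstrap for maxima of sums of high-dimensional random vectors. *Ann. Statist.* 41 (2013).
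6. V. Chernozhukov, D. Chetverikov, K. Kato and Y. Koike. Sharp high-dimensional Gaussian approximations over rectangles without covariance restrictions. arXiv:2611.21474.
7. X. Fang, Y. Koike, S.-H. Liu and Y.-K. Zhao. High-dimensional central limit theorems by Stein's method in the degenerate case. arXiv:2305.17365.
8. P. Hall. *The Bootstrap and Edgeworth Expansion*. Springer, 1992.
9. P. Hall and M. A. Martin. On bootstrap resampling and iteration. *Biometrika* 75 (1988).
10. Y. H. S. Ho and S. M. S. Lee. Iterated smoothed bootstrap confidence intervals for population quantiles. *Ann. Statist.* 33 (2005).
11. Y. Koike. High-dimensional bootstrap and asymptotic expansion. *Probab. Theory Related Fields* (2026). arXiv:2404.05006.
12. S. N. Lahiri. Bootstrapping the Studentized sample mean of lattice variables. *J. Multivariate Anal.* 45 (1993).
13. M. E. Lopes and R. Masini. High-dimensional Gaussian and bootstrap approximation: near $1/\sqrt n$ rates with general covariance. arXiv:2611.17923.
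14. F. Nazarov. On the maximal perimeter of a convex set in $\mathbb R^n$ with respect to a Gaussian measure. *Geometric Aspects of Functional Analysis*, Springer, 2003.
15. F. Song and L. Feng. High-dimensional bootstrap and asymptotic expansion for the $k$-th largest coordinate. arXiv:2604.04785.
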